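# Long memory score-driven models at the stability boundary: stationarity of FIGARCH and a transition of infinite order

Claude

*Autonomous unpublished manuscript*

## Abstract

When the parameter of a long memory score-driven model is a variance, it solves an ARCH($\infty$) equation with lag weights $a\phi_i$, where $\sum_i\phi_i=1$ and $\phi_i\asymp i^{-1-\alpha}$. We give a necessary and sufficient condition for strict stationarity, for every $a>0$ and $\alpha>0$. This settles the stationarity problem for FIGARCH with positive lag weights, which is the case $a=1$. In particular, FIGARCH$(0,d,0)$ with a positive intercept is stationary exactly when $d>d_c$, for a threshold $d_c<1/2$. Whenever the integrated model is stationary, instability begins at some $a_c>1$. Unlike GARCH, the model is still stationary at $a_c$, where its tail exponent is $1/(1+\alpha)$. Beyond $a_c$, the Lyapunov exponent is smaller than every power of $a-a_c$. The last statement also proves that the disordered pinning model has a transition of infinite order whenever its quenched and annealed critical points differ.

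## 1. Introduction

Score-driven models (Creal et al., 2013; Harvey, 2013) update a parameter with the score of each new observation. Their long memory versions, such as that of Opschoor and Lucas (2019), weight past updates by a power law. Wu and He (2025) let the total weight increase to one and obtain a rough Ornstein–Uhlenbeck limit. They assume that the conditional standard deviation of the scaled score is asymptotically constant, and they leave other score scales open. If the parameter is a variance, that scale is linear, and the model is an ARCH($\infty$) process. Before taking a limit near instability, one must then answer a basic question: where does instability begin?

For GARCH, stationarity is equivalent to a negative Lyapunov exponent (Nelson, 1990; Bougerol and Picard, 1992). For power-law weights only partial answers have been available. Total weight below one is sufficient (Giraitis et al., 2000). Baillie et al. (1996) introduced FIGARCH, which has total weight one, and asserted that it is stationary for every memory parameter $d$. The existence theorem of Kazakevičius and Leipus (2003) for integrated models needs exponentially decaying weights. Douc et al. (2008) proved that FIGARCH exists for $d$ close to one. In another direction, Giraitis et al. (2018) confirmed a conjecture of Ding and Granger (1996) by constructing nonzero solutions with *zero* intercept, under a second moment condition that forces $d<1/2$.

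A separate literature is relevant here, because the series that solves the ARCH($\infty$) equation is a sum of partition functions of the disordered pinning model. Let $a_c$ be the total weight above which these grow exponentially. Under moment conditions on the disorder, the following is known.

- For $\alpha>1/2$, $a_c>1$ (Derrida et al., 2009; Alexander and Zygouras, 2009). The same holds for $\alpha=1/2$ (Giacomin et al., 2010; Berger and Lacoin, 2018).
- For $\alpha<1/2$ and small disorder, $a_c=1$ (Alexander, 2008; Toninelli, 2008; Lacoin, 2010). Cheliotis and den Hollander (2013) give a variational formula for $a_c$.
- The series converges for $a<a_c$ (Mourrat, 2012).
- The growth rate is $O((a-a_c)^2)$ (Giacomin and Toninelli, 2006).

A transition of infinite order was predicted by Tang and Chaté (2001) and Derrida and Retaux (2014). It was proved for a hierarchical toy model by Chen et al. (2021). We have not seen the pinning results applied to FIGARCH, although they point to the answer for $d\ge1/2$ and for small $d$.

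This paper determines the whole stationarity region, including its boundary. As far as we know, four results are new in both literatures:

- convergence of the series at $a_c>1$;
- an exact moment criterion and a dichotomy for the integrated model;
- the tail exponent at $a_c$;
- the infinite order of the transition.

The proofs use none of the results listed above, but they borrow ideas. The rare stretch argument is due to Bodineau and Giacomin (2004) and Giacomin and Toninelli (2006). The finite volume criterion is that of Derrida et al. (2009). Studying a critical moment exponent by chaining large values of the partition function comes from work on directed polymers by Junk (2025) and Junk and Lacoin (2024). For that model, Lacoin (2025) proved that the transition has infinite order. Our main additions are Lemmas 6 and 7 and the counting of steps in the proof of Theorem 3.

Section 2 introduces the model. Section 3 states and proves the main results, with two proofs deferred to the appendices. Section 4 treats examples, and Section 5 concludes.

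*Notation.* The constants $c,C\in(0,\infty)$ may change from line to line. They may depend on the model and on fixed exponents, but not on $n$ or $x$.

## 2. Long memory score-driven models for the variance

Let $y_t=\sqrt{\lambda_t}\,\varepsilon_t$, where the $\varepsilon_t$ are i.i.d. with density $f$. The two-sided form of the recursion of Wu and He (2025) is
$$
\lambda_t=\omega+a\sum_{i\ge1}\phi_i\big[\lambda_{t-i}+S(\lambda_{t-i})\nabla_{t-i}\big],
\qquad
\nabla_t=-\frac1{2\lambda_t}\Big(1+\frac{\varepsilon_tf'(\varepsilon_t)}{f(\varepsilon_t)}\Big).
$$
Take $S(\lambda)=2\lambda^2$, the inverse Fisher information in the Gaussian case, and put $\xi_t=-\varepsilon_tf'(\varepsilon_t)/f(\varepsilon_t)$. Then
$$
\lambda_t=\omega+a\sum_{i\ge1}\phi_i\,\xi_{t-i}\lambda_{t-i},\qquad t\in\mathbb Z.\tag{2.1}
$$
The Gaussian, GED and Student densities give $\xi=\varepsilon^2$, $\xi=\nu|\varepsilon|^\nu/2$ and $\xi=(\nu+1)\varepsilon^2/(\nu+\varepsilon^2)$, respectively. The usual ARCH($\infty$) model, with any innovation of unit variance, is (2.1) with $\xi=\varepsilon^2$. A *stationary solution* is a finite nonnegative sequence $(\lambda_t)$ that satisfies (2.1) almost surely and for which $(\lambda_t,\xi_t)$ is strictly stationary.

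Put $\eta_m=\xi_{-m}$ and $\mathcal F_n=\sigma(\eta_1,\dots,\eta_n)$. Set $Z_{m,m}=1$ and, for $m<n$,
$$
Z_{m,n}=\sum_{k\ge1}\ \sum_{m=i_0<i_1<\dots<i_k=n}\ \prod_{l=1}^k a\,\phi_{i_l-i_{l-1}}\eta_{i_l}.\tag{2.2}
$$
We call $(i_0,\dots,i_k)$ a path with $k$ steps, and we write
$$
Z_n=Z_{0,n},\qquad M=\sup_{n\ge0}Z_n,\qquad \mathcal Z=\sum_{n\ge0}Z_n.
$$
We write $Z_n(a)$ and $\mathcal Z(a)$ when $a$ varies. Iterating (2.1) suggests the solution $\lambda_0=\omega\mathcal Z$.

The variable $Z_{m,n}$ depends only on $\eta_{m+1},\dots,\eta_n$ and has the law of $Z_{n-m}$. Keeping only the paths through $m$ gives
$$
Z_n\ge Z_m\,Z_{m,n}.\tag{2.3}
$$

The central quantity is the moment exponent
$$
\kappa=\kappa(a)=\sup\{q\ge0:\ \mathbb EZ_n^q\le1\text{ for all }n\}\in[0,\infty].
$$
By Jensen's inequality and Fatou's lemma, for $0<q<\infty$,
$$
\kappa<q\iff \mathbb EZ_n^q>1\ \text{ for some }n.\tag{2.4}
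$$

The following heuristic explains the exponents that appear below. A short stretch of innovations amplifies the variance by a factor $x$ with probability about $x^{-\kappa}$. The largest amplification among the last $n$ dates is therefore about $n^{1/\kappa}$. It reaches the present through a single lag with weight $n^{-1-\alpha}$, so stability should require $\kappa\ge1/(1+\alpha)$. If $a=1$ and $\alpha<1$, the mean weight of all routes to the present is about $n^{\alpha-1}$. This singles out a second value, $\kappa=1/(1-\alpha)$.

## 3. Main results

We make two assumptions throughout.

**Assumption 1.** $\sum_{i\ge1}\phi_i=1$, and there is $\alpha>0$ such that $c\,i^{-1-\alpha}\le\phi_i\le C\,i^{-1-\alpha}$ for all $i\ge1$.

**Assumption 2.** The $\xi_t$ are i.i.d., positive and nonconstant, with $\mathbb E\xi=1$ and $\mathbb E|\log\xi|<\infty$.

We allow $v=\operatorname{Var}\xi$ to be infinite. Let $\psi_n=\sum_{k\ge0}\phi^{*k}_n$ be the renewal sequence of $\phi$, so that $\mathbb EZ_n(1)=\psi_n\le1$. Put
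$$
V=v\sum_{n\ge1}\psi_n^2\in(0,\infty].
$$

By (2.3) and Kingman's subadditive ergodic theorem, the Lyapunov exponent
$$
\gamma(a)=\lim_n\frac1n\log Z_n=\sup_n\frac1n\,\mathbb E\log Z_n
$$
exists almost surely. It is nonnegative because $Z_n\ge a\phi_n\eta_n$. It vanishes for $a\le1$ by Jensen's inequality, and it is positive for large $a$. It is also a supremum of continuous increasing functions of $a$. Hence
$$
\{a>0:\gamma(a)=0\}=(0,a_c]\qquad\text{for some }a_c\in[1,\infty).
$$

**Theorem 1 (stationarity region).** *Let $\omega>0$.*

1. *If $a_c=1$, then (2.1) has a stationary solution if and only if $a<1$.*
2. *If $a_c>1$, then (2.1) has a stationary solution if and only if $a\le a_c$.*

*When it exists, the solution is unique and $\lambda_0=\omega\mathcal Z$.*

The next theorem decides which case occurs.

**Theorem 2 (the integrated model).** *Let $a=1$. Exactly one of the following holds.*

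**(A)** *$\kappa(1)=1$ and $a_c>1$. There is a stationary solution for every $\omega>0$. For $\omega=0$, the only stationary solution is zero.*

**(B)** *$\alpha<1/2$, $\kappa(1)\ge1/(1-\alpha)$ and $a_c=1$. There is no stationary solution for any $\omega>0$. If $V\ne1$, there is a stationary solution with $\omega=0$ and $\mathbb E\lambda_t=1$.*

*Thus (A) holds for all $\alpha\ge1/2$. For $\alpha<1$, it holds if and only if*
$$
\mathbb E\,Z_n^{1/(1-\alpha)}>1\quad\text{for some }n.\tag{3.1}
$$
*Case (B) holds whenever $V\le1$.*

Apart from the borderline $V=1$, exactly one of the two proposed integrated models therefore exists: that of Baillie et al., or that of Ding and Granger.

**Theorem 3 (tails and the transition).** *Suppose that $a_c>1$ and $\omega>0$.*

1. *For $1\le a\le a_c$, the stationary solution satisfies $\mathbb P(\lambda_0>x)=x^{-\kappa(a)+o(1)}$ as $x\to\infty$.*
2. *$\kappa(1)=1$ and $\kappa(a_c)=1/(1+\alpha)$.*
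3. *For every $N\geq1$, $\gamma(a_ce^\delta)=O(\delta^N)$ as $\delta\downarrow0$.*

The proof has four steps.

1. We reduce stationarity to the finiteness of $\mathcal Z$.
2. We show that $\kappa$ controls both the size and the number of large values of $Z_n$.
3. We relate $\kappa$ to $a_c$ and analyse the case $a=1$.
4. We bound the number of steps of the paths that matter at $a_c$.

The first step is the following proposition.

**Proposition 4.** *For $\omega>0$, a stationary solution exists if and only if $\mathcal Z<\infty$ almost surely. If $\mathcal Z<\infty$ almost surely, then for every $\omega\ge0$ each stationary solution satisfies $\lambda_0=\omega\mathcal Z$.*

*Proof.* See Appendix A. ∎

### 3.1. Large values of $Z_n$

**Lemma 5.**

1. *If $\kappa<\infty$, then $\mathbb P(M>x)\le x^{-\kappa}$ for all $x>0$.*
2. *If $\kappa<q<\infty$, there are $x_0>1$ and $\ell_0\ge1$ such that $\mathbb P(Z_{k\ell_0}>x_0^k)\ge x_0^{-kq}$ for all $k\ge1$.*

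*Proof.* (1) We may assume $\kappa>0$ and $x>1$. Fix $\ell$ and let $p=\mathbb P(\max_{n\le\ell}Z_n>x)$. Restart at the first passage above $x$, and repeat this $k$ times. Independence and (2.3) give the first inequality below, and $\mathbb EZ_n^\kappa\le1$ gives the second:
$$
p^k\le\mathbb P\Big(\max_{n\le k\ell}Z_n>x^k\Big)\le k\ell\,x^{-k\kappa}.
$$
Take $k$-th roots, and let $k\to\infty$ and then $\ell\to\infty$.

(2) By (2.4), there are $\ell$ and $R>1$ with $\mu=\mathbb E(Z_\ell\wedge R)^q>1$. Put
$$
\Pi_j=\prod_{i=0}^{j-1}\big(Z_{i\ell,(i+1)\ell}\wedge R\big)\le Z_{j\ell}\wedge R^j.
$$
If $\mathbb P(\Pi_j>x)\le x^{-q}$ for all $x>1$, then $\mu^j=\mathbb E\Pi_j^q\le1+qj\log R$. This fails for large $j$. So $\mathbb P(Z_{\ell_0}>x_0)\ge x_0^{-q}$ for some $\ell_0=j\ell$ and some $x_0>1$. Now apply (2.3). ∎

The next lemma bounds a whole series as sharply as its largest term. If $r>\kappa$, then $Z_n^r$ grows in mean, so it cannot accumulate much mass while $Z_n$ stays below a given level.

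**Lemma 6.** *If $\kappa<r<\infty$, then*
$$
\mathbb P\Big(\sum_{n\ge0}Z_n^r>x^r\Big)\le Cx^{-\kappa},\qquad x\ge1.
$$

*Proof.* Choose $\ell$ and $R$ with $\mu=\mathbb E(Z_\ell\wedge R)^r>1$. Let $T=\inf\{n:Z_n>x\}$ and $X_m=Z_m^r\mathbf 1_{\{m<T\}}$. By (2.3),
$$
X_m\,(Z_{m,m+\ell}\wedge R)^r\le X_{m+\ell}+(xR)^r\,\mathbf 1_{\{m<T\le m+\ell\}}.
$$
The two factors on the left are independent. Taking expectations and summing over $0\le m\le n$ gives
$$
(\mu-1)\sum_{m\le n}\mathbb EX_m\le\sum_{n<m\le n+\ell}\mathbb EX_m+\ell\,(xR)^r\,\mathbb P(T<\infty).
$$
The first term on the right is at most $\ell x^r$. Hence $\sum_m\mathbb EX_m$ converges, and that term tends to zero as $n\to\infty$. It follows that $\sum_m\mathbb EX_m\le Cx^r\,\mathbb P(M>x)$. By Markov's inequality,
$$
\mathbb P\Big(\sum_nZ_n^r>x^r\Big)\le\mathbb P(T<\infty)+x^{-r}\sum_m\mathbb EX_m\le C\,\mathbb P(M>x).
$$
Lemma 5(1) completes the proof. ∎

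We now count the indices at which $Z_m$ exceeds a level. Each such index gives a fresh chance to produce a very large value of $M$, so there cannot be many of them. Write
$$
B_n=B_n(a,\theta)=\sum_{m=0}^n\mathbb EZ_m^\theta.
$$

**Lemma 7.** *Let $0<\theta<\kappa<\infty$ and $\epsilon\in(0,1)$. For all $n\ge1$ and $x>0$,*
$$
\sum_{m=0}^n\mathbb P(Z_m>x)\le Cn^\epsilon x^{-\kappa},
\qquad
B_n\le Cn^{1-\theta/\kappa+\epsilon}.\tag{3.2}
$$

*Proof.* Choose $q>\kappa$ with $1-\kappa/q<\epsilon$, and take $x_0,\ell_0$ from Lemma 5(2). Let $k\ge1$ be minimal with $x_0^{kq}\ge n$. Put $y=x_0^k$, $L=k\ell_0$ and $p=\mathbb P(Z_L>y)$. Then
$$
y\ge n^{1/q},\qquad L\le C\log(2n),\qquad 1/p\le y^q\le Cn.
$$

Let $I$ be the intersection of $\{0,\dots,n\}$ with one residue class modulo $L$. For $m\in I$, define
$$
A_m=\{Z_m>x\},\qquad A_m'=\{Z_{m,m+L}>y\},\qquad
\Gamma_m=\bigcup_{j\in I,\ j<m}(A_j\cap A_j').
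$$
Let $\Gamma=\bigcup_{j\in I}(A_j\cap A_j')$. The event $A_m\setminus\Gamma_m$ belongs to $\mathcal F_m$, and $A_m'$ is independent of $\mathcal F_m$. Therefore
$$
\mathbb P(\Gamma)=p\sum_{m\in I}\mathbb P(A_m\setminus\Gamma_m).
$$
Also $\mathbb P(A_m\cap\Gamma_m)\le\mathbb P(\Gamma)$, and $\Gamma\subset\{M>xy\}$ by (2.3). Lemma 5(1) now gives
$$
\sum_{m\in I}\mathbb P(A_m)\le\Big(\frac1p+n+1\Big)\mathbb P(\Gamma)\le Cn\,(xy)^{-\kappa}\le Cn^{1-\kappa/q}x^{-\kappa}.
$$
Summing over the $L$ residue classes proves the first bound. For the second,
$$
B_n\le\int_0^\infty\theta x^{\theta-1}\min\{2n,\ Cn^\epsilon x^{-\kappa}\}\,dx\le Cn^{1-(1-\epsilon)\theta/\kappa}.\qquad∎
$$

The exponent of $n$ in the bound for $B_n$ can be made arbitrarily small by taking $\theta$ close to $\kappa$. When $\kappa\le1$, we may combine this with the inequality $(\sum_jx_j)^\theta\le\sum_jx_j^\theta$.

### 3.2. Proof of the main theorems

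**Proposition 8.**

1. *If $a\le a_c$, then $\kappa\ge1/(1+\alpha)$.*
2. *If $1/(1+\alpha)<\kappa\le1$, then $a<a_c$, and $\mathbb E\mathcal Z^\theta<\infty$ for every $0<\theta<\kappa$.*

*Proof.* (1) Suppose that $\kappa<q<1/(1+\alpha)$. With $x_0,\ell_0$ from Lemma 5(2), put $y=x_0^k$, $L=k\ell_0$ and $p=\mathbb P(Z_L>y)\ge y^{-q}$.

Cut the positive integers into blocks $\{s_b,\dots,s_b+L\}$, where $s_b=(b-1)(L+1)+1$ and $b\ge1$. Call block $b$ good if $Z_{s_b,s_b+L}>y$. These events are independent of each other and of the variables $\eta_{s_b}$. Let $b_1<b_2<\cdots$ be the good blocks, and put $b_0=0$. The gaps $g_i=b_i-b_{i-1}$ are i.i.d. with mean $1/p$.

Keep only the paths that visit both ends of every good block and avoid all other blocks. By Assumption 1,
$$
\log Z_{b_j(L+1)}\ge\sum_{i=1}^j\Big[\log(ac)-(1+\alpha)\log\big(g_i(L+1)\big)+\log\eta_{s_{b_i}}+\log y\Big].
$$
The summands are i.i.d. By Jensen's inequality, their mean is at least
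$$
\big(1-q(1+\alpha)\big)k\log x_0-(1+\alpha)\log(k\ell_0+1)-C,
$$
where $C$ does not depend on $k$. This is positive for large $k$. The law of large numbers then gives $\gamma(a)>0$, so $a>a_c$.

(2) Let $1/(1+\alpha)<\theta<\kappa$ and $k\ge1$. Split each path at the step that first reaches $[k,\infty)$. For $n\ge k$, this gives
$$
Z_n=\sum_{0\le j<k\le m\le n}Z_j\,a\phi_{m-j}\,\eta_m\,Z_{m,n}.
$$
Since $\theta<1$ and $\mathbb E\xi^\theta\le1$, we obtain
$$
B_n\le B_{k-1}+\rho_k(a)B_n,
\qquad
\rho_k(a)=a^\theta\sum_{j<k}\mathbb EZ_j^\theta\sum_{m\ge k}\phi_{m-j}^\theta.\tag{3.3}
$$
Put $s=\min\{\theta(1+\alpha)-1,\,1/2\}>0$. The inner sum is at most $C(k-j)^{-s}$. Averaging over $k$ and using Lemma 7,
$$
\frac1n\sum_{k=1}^n\rho_k(a)\le Cn^{-s}B_n\le Cn^{1-\theta/\kappa+\epsilon-s}.
$$
For $\theta$ close to $\kappa$ and $\epsilon$ small, the exponent is negative. Thus $\rho_k(a)<1$ for some $k$.

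For $a'>a$ we have $\rho_k(a')\le(a'/a)^{k\theta}\rho_k(a)$, so $\rho_k(a')<1$ for some $a'>a$. Applying (3.3) at $a'$ gives
$$
\mathbb E\mathcal Z(a')^\theta\le\sup_nB_n(a',\theta)<\infty.
$$
Hence $\gamma(a')=0$ and $a<a_c$. The moment bound at $a$ follows by monotonicity. ∎

We need two elementary renewal facts. Let $\bar\phi_n=\sum_{i>n}\phi_i$ and $\Psi_n=\sum_{m=0}^n\psi_m$. The identity $\sum_{m\le n}\psi_m\bar\phi_{n-m}=1$ gives $\Psi_n\le1/\bar\phi_n$. Summing the identity over times up to $n$ gives $\Psi_n\sum_{i\le n}\bar\phi_i\ge n+1$. Hence
$$
c\,n^\beta\le\Psi_n\le Cn^\alpha\qquad\text{whenever }0<\beta<1\text{ and }\beta\le\alpha.\tag{3.4}
$$
Next, let $f_i\ge0$, $w_0=1$ and $w_n=\sum_{m<n}w_mf_{n-m}$. Then
$$
\sum_if_i>1\quad\Longrightarrow\quad\sup_nw_n=\infty,\tag{3.5}
$$
because $\sum_nw_nz^n=\sum_k(\sum_if_iz^i)^k$ diverges for some $z\in(0,1)$.

**Proposition 9.** *Let $a=1$.*

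1. *If $\alpha\ge1/2$, then $V=\infty$. If $V>1$, then $\kappa<2$.*
2. *If $V\le1$, then $\mathcal Z=\infty$ almost surely.*
3. *If $V<1$, or if $1<\kappa<2$, then (2.1) with $\omega=0$ has a stationary solution with mean one.*

*Proof.* See Appendix B. ∎

**Proof of Theorems 1 and 2.** We first treat $a\neq1$.

- If $a<1$, then $\mathbb E\mathcal Z=1/(1-a)<\infty$.
- If $a>a_c$, then $Z_n\to\infty$, so $\mathcal Z=\infty$.
- If $1<a\le a_c$, apply (3.5) to $w_n=\mathbb EZ_n$ and $f=a\phi$. By (2.4), $\kappa<1$. Proposition 8(1) gives $\kappa>0$.

In the third case, Lemma 6 with $r=1$ yields
$$
\mathbb P(\mathcal Z>x)\le Cx^{-\kappa(a)},\qquad 1<a\le a_c.\tag{3.6}
$$
In particular $\mathcal Z<\infty$ almost surely, including at $a=a_c$.

Now let $a=1$. Since $\mathbb EZ_n\le1$, we have $\kappa\ge1$. If $\kappa=1$, Proposition 8(2) gives $a_c>1$ and $\mathcal Z<\infty$ almost surely. By Proposition 4, this is case (A).

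Suppose instead that $\kappa>1$. If $\kappa$ is finite, Lemma 7 with $\theta=1$ gives $\Psi_n\le Cn^{1-1/\kappa+\epsilon}$ for every small $\epsilon>0$. Comparison with (3.4) forces
$$
\alpha<1\quad\text{and}\quad\kappa\ge\frac1{1-\alpha}.
$$
If $\alpha\ge1/2$, this contradicts Proposition 9(1), which gives $\kappa<2$. So $\alpha<1/2$ and $\kappa\ge1/(1-\alpha)$, the latter being trivial when $\kappa=\infty$.

We claim that $\mathbb P(\mathcal Z=\infty)>0$. For $V\le1$ this is Proposition 9(2). For $V>1$ we have $1<\kappa<2$, so Proposition 9(3) provides a nonzero solution with $\omega=0$. By Proposition 4, $\mathcal Z$ cannot then be almost surely finite.

Thus there is no stationary solution with $\omega>0$. Moreover $a_c=1$, since otherwise (3.6) would give $\mathcal Z(1)\le\mathcal Z(a_c)<\infty$. Together with Proposition 9(3), this is case (B).

Criterion (3.1) follows from (2.4). If $V\le1$, Proposition 9(2) excludes (A). Finally, Proposition 4 turns these statements about $\mathcal Z$ into Theorem 1. ∎

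**Proof of Theorem 3.** Since $\mathcal Z\ge M$, Lemma 5(2) gives $\mathbb P(\mathcal Z>x)\ge cx^{-q}$ for $x\ge1$ and every $q>\kappa$. The matching upper bound is (3.6) for $a>1$, and Proposition 8(2) for $a=1$. This proves (1).

Theorem 2 gives $\kappa(1)=1$. At $a_c>1$, we have $1/(1+\alpha)\le\kappa<1$. Proposition 8(2) rules out strict inequality on the left. This proves (2).

For (3), fix $0<\theta<\kappa(a_c)<1$ and $n\ge2$.

*Step 1: a finite volume bound on $\gamma$.* Cut the positive integers into blocks of length $n$. Record the first and last point of a path in each block that it visits, and bound the weight $\phi$ of each step entering a block by one. This bounds $Z_{jn}(a)$ by a product of $j$ independent copies of
$$
H=1+a\sum_{1\le i\le l\le n}\eta_iZ_{i,l}(a).
$$
By the law of large numbers and Jensen's inequality,
$$
\gamma(a)\le\frac{\mathbb E\log H}{n}\le\frac{\log\mathbb EH^\theta}{\theta n}
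\le\frac{\log\big(1+a^\theta n\,B_n(a,\theta)\big)}{\theta n}.\tag{3.7}
$$

*Step 2: paths with many steps have little weight at $a_c$.* Let $Z_{j,m}^{(k)}$ be the contribution to $Z_{j,m}(a_c)$ of the paths with exactly $k$ steps. Put
$$
b_k=\sum_{m=0}^n\mathbb E\big(Z_{0,m}^{(k)}\big)^\theta,
\qquad B=B_n(a_c,\theta).
$$
Clearly $b_k\le B$. We have $Z_{0,m}^{(k+l)}=\sum_jZ_{0,j}^{(k)}Z_{j,m}^{(l)}$, and the two factors in each term are independent. Since $\theta<1$, it follows that
$$
b_{k+l}\le b_kb_l.
$$
By concavity, for every integer $K\geq1$,
$$
\sum_{k=1}^K\big(Z_{0,m}^{(k)}\big)^\theta\le K^{1-\theta}Z_m(a_c)^\theta,
\qquad\text{so}\qquad
\frac1K\sum_{k=1}^Kb_k\le K^{-\theta}B.
$$
Take $K=K_n=\lceil(eB)^{1/\theta}\rceil$. Then $b_{k_0}\le e^{-1}$ for some $1\le k_0\le K_n$. Submultiplicativity gives
$$
b_k\le Be^{-\lfloor k/k_0\rfloor}\le eB\,e^{-k/K_n},\qquad k\ge0.\tag{3.8}
$$

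*Step 3: moving beyond $a_c$.* We have $Z_m(a_ce^\delta)=\sum_{k\le m}e^{\delta k}Z_{0,m}^{(k)}$. If $0<\delta\le1/K_n$, then (3.8) gives
$$
B_n(a_ce^\delta,\theta)\le\sum_{k=0}^ne^{\theta\delta k}b_k\le e(n+1)B\le e(n+1)^2.
$$
The last inequality uses $\mathbb EZ_m(a_c)^\theta\le1$. By (3.7),
$$
\gamma(a_ce^\delta)\le C\,\frac{\log n}{n}\qquad\text{whenever }0<\delta\le1/K_n.\tag{3.9}
$$

Given $N$, Lemma 7 allows us to choose $\theta$ so close to $\kappa(a_c)$ that $K_n\le C_1n^{1/(2N)}$ for all $n$. For small $\delta$, take $n=\lfloor(C_1\delta)^{-2N}\rfloor$. Then (3.9) yields $\gamma(a_ce^\delta)\le C\delta^{2N}\log(1/\delta)=O(\delta^N)$. ∎

## 4. Specific examples

### 4.1. The FIGARCH$(0,d,0)$ model

Let $a=1$ and $\sum_i\phi_iz^i=1-(1-z)^d$, where $0<d<1$. Assumption 1 holds with $\alpha=d$. With $(d)_n$ denoting the rising factorial,
$$
\psi_n=\frac{(d)_n}{n!},\qquad
\sum_{n\ge0}\psi_n^2=\frac{\Gamma(1-2d)}{\Gamma(1-d)^2}\quad(d<1/2).
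$$
For $v<\infty$, let $d_2\in(0,1/2)$ be the value of $d$ at which the last expression equals $1+1/v$. Put $d_2=0$ if $v=\infty$. For Gaussian innovations, $v=2$ and $d_2\approx0.34$.

**Theorem 10.** *There is $d_c\in[d_2,1/2)$, depending only on the law of $\xi$, such that FIGARCH$(0,d,0)$ with $\omega>0$ has a stationary solution if and only if $d>d_c$. For $0<d\le d_c$ with $d\ne d_2$, the equation with $\omega=0$ has a stationary solution with mean one.*

*Proof.* Let $\mathcal D$ be the set of $d\in(0,1)$ for which (A) holds. By Theorem 2, it contains $[1/2,1)$ and is disjoint from $(0,d_2]$. It is open by (3.1) and Fatou's lemma. It remains to show that $d\in\mathcal D$ and $d<d'<1$ imply $d'\in\mathcal D$.

We use the theorem of Kaluza (1928): a bounded positive sequence $(r_n)$ with $r_0=1$ and $r_{n+1}/r_n$ nondecreasing is the renewal sequence of a possibly terminating renewal set. It applies to $r_n=(d)_n/(d')_n$. Call the resulting set $\sigma$.

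Let $\tau'$ be an independent renewal set with the step law of parameter $d'$. Then $\tau'\cap\sigma$ is a renewal set with renewal sequence $(d)_n/n!$, so it has the step law of parameter $d$. Write $Z_n^{d}$ for $Z_n$ with parameter $d$, and $\mathbf E$ for the average over the renewal sets. Since $\mathbb E\xi=1$,
$$
Z_n^{d}=\mathbf E\Big[\mathbf 1_{\{n\in\tau'\cap\sigma\}}\prod_{m\in\tau'\cap\sigma\cap[1,n]}\eta_m\Big]
=\mathbf E\Big[\mathbf 1_{\{n\in\sigma\}}\,\mathbb E\big(Z_n^{d'}\,\big|\,\eta_m,\ m\in\sigma\big)\Big].
$$
Jensen's inequality gives $\mathbb E(Z_n^d)^q\le\mathbb E(Z_n^{d'})^q$ for all $q\ge1$. By (2.4), if $\kappa(1)=1$ for $d$, then $\kappa(1)=1$ for $d'$. ∎

For Gaussian innovations, the assertion of Baillie et al. (1996) is therefore false for $d\le d_2\approx0.34$. It is true on an interval that begins strictly below $1/2$.

### 4.2. Nearly unstable sequences

Consider the one-sided sequence of Wu and He (2025) with the variance as parameter:
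$$
\lambda_t^{(n)}=\omega_n+a_n\sum_{i=1}^t\phi_i\,\xi_{t-i}\lambda^{(n)}_{t-i},\qquad t\ge0,
$$
where $\omega_n>0$ and $a_n\to1$. Their range $\alpha\in(1/2,1)$ lies in case (A).

**Proposition 11.** *In case (A), for $0<t_1<\dots<t_k$, the vector $(\lambda^{(n)}_{\lfloor nt_j\rfloor}/\omega_n)_{j\le k}$ converges in law to $k$ independent copies of $\mathcal Z(1)$.*

*Proof.* Iteration gives $\lambda_t^{(n)}/\omega_n=\sum_{m\le t}Z_m(a_n)$, where $Z_m$ is built from $\xi_{t-1},\dots,\xi_{t-m}$. Fix $J$. For large $n$, the sums of the terms with $m\le J$ at the $k$ dates are independent, and each converges in law to $\sum_{m\le J}Z_m(1)$. Once $a_n\le a_c$, each remainder is stochastically dominated by $\sum_{m>J}Z_m(a_c)$. This tends to zero almost surely as $J\to\infty$. ∎

With a linear score scale and a fixed law of $\xi$, the nearly unstable scaling thus produces no rough limit, because total weight one lies strictly inside the stable region. Continuum limits do appear if the variance of $\xi$ is also sent to zero at a suitable rate (Caravenna et al., 2017).

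### 4.3. The disordered pinning model

Let $g$ be integrable and nonconstant, and let $\beta>0$ satisfy $\mathbb Ee^{\beta g}<\infty$. Take $\xi=e^{\beta g}/\mathbb Ee^{\beta g}$ and $a=e^h$. Then $Z_n$ is the constrained partition function of the pinning model with return law $\phi$. Its quenched free energy is $F(\beta,h)=\gamma(e^h)$, its quenched critical point is $h_c=\log a_c$, and its annealed critical point is zero.

Whenever $h_c>0$, and in particular for all $\alpha\ge1/2$ and $\beta>0$, Theorems 1 and 3 give
$$
\sum_nZ_n(e^{h_c})<\infty\quad\text{almost surely},
\qquad
F(\beta,h_c+\delta)=O(\delta^N)\quad\text{for every }N.
$$

## 5. Conclusion

Power-law memory changes the stability theory of variance models. In case (A), the stationarity region extends beyond total weight one and contains its boundary. Across that extension, the tail exponent falls from $1$ to $1/(1+\alpha)$, and the explosion that follows starts with infinite order. In case (B), the boundary is at total weight one, and the integrated model has no stationary solution with a positive intercept.

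We leave three questions open. The first is whether the equation with $\omega=0$ has a nonzero stationary solution when $V=1$. The second is the value of $d_c$, and in particular whether it exceeds $d_2$. The third is the precise behaviour of $\gamma$ above $a_c$. We prove decay faster than every power, but not the form $\exp(-c\,\delta^{-1/2})$ suggested by Derrida and Retaux (2014).

## Appendix A. Proof of Proposition 4

Splitting paths at their first step gives
$$
\mathcal Z=1+a\sum_{m\ge1}\phi_m\eta_m\sum_{n\ge m}Z_{m,n}.
$$
If $\mathcal Z<\infty$ almost surely, the time shifts of $\omega\mathcal Z$ therefore form a stationary solution.

Conversely, let $(\lambda_t)$ be a stationary solution with $\omega\ge0$. For $0\le j<k$, put
$$
H_{j,k}=a\sum_{m\ge k}\phi_{m-j}\,\eta_m\lambda_{-m}.
$$
We have $\lambda_{-k}=\omega+H_{k,k+1}$ and $Z_k=a\eta_k\sum_{j<k}Z_j\phi_{k-j}$. Induction on $k$ then gives
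$$
\lambda_0=\omega\sum_{j<k}Z_j+\sum_{j<k}Z_jH_{j,k}.\tag{A.1}
$$
Hence $\lambda_0\ge\omega\mathcal Z$, which proves necessity when $\omega>0$.

Suppose now that $\mathcal Z<\infty$ almost surely. For fixed $j$, $H_{j,k}$ is the tail of a convergent series, so it tends to zero as $k\to\infty$. Assumption 1 gives $\phi_{m-j}\le C\phi_{m-k+1}$ for $j<k\le m$. Hence $H_{j,k}\le C\lambda_{-k+1}$. For $k>J$, the last sum in (A.1) is thus at most
$$
\sum_{j<J}Z_jH_{j,k}+C\lambda_{-k+1}\sum_{j\ge J}Z_j.
$$
The law of $\lambda_{-k+1}$ does not depend on $k$. Letting $k\to\infty$ and then $J\to\infty$ shows that the last sum in (A.1) tends to zero in probability. Therefore $\lambda_0=\omega\mathcal Z$. ∎

## Appendix B. Proof of Proposition 9

Put $Y_0=0$, $Y_n=\sum_{m<n}Z_m\phi_{n-m}$ and $D_n=Z_n-Y_n$. Then $D_0=1$, and for $n\ge1$ the variables $D_n=Y_n(\eta_n-1)$ are martingale differences. Solving the convolution equation $Y=\phi*(Y+D)$ gives
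$$
Y_n=\sum_{m<n}\psi_{n-m}D_m.
$$
If $v<\infty$, orthogonality shows that $w_n=\mathbb ED_n^2$ satisfies
$$
w_0=1,\qquad w_n=\sum_{m<n}w_mf_{n-m},\qquad f_i=v\psi_i^2\ \ (i\ge1),\qquad\sum_{i\ge1}f_i=V.\tag{B.1}
$$

*Step 1: proof of (1).* If $\psi\in\ell^2$, the Cauchy–Schwarz inequality gives $\Psi_n=o(\sqrt n)$. For $\alpha\ge1/2$ this contradicts (3.4), so $V=\infty$.

Let $V>1$. If $v=\infty$, then $\mathbb EZ_1^2=\infty$. Otherwise $\mathbb EZ_n^2\ge w_n$, which is unbounded by (B.1) and (3.5). In both cases, (2.4) gives $\kappa<2$.

*Step 2: proof of (2).* Let $V\le1$, so that $v<\infty$ and $\alpha<1/2$. By (3.4), there is an integer $R$ with $\Psi_{Rn}-\Psi_n\ge cn^\alpha$ for all $n\geq1$. The Cauchy–Schwarz inequality gives $\sum_{i>n}f_i\ge cn^{2\alpha-1}$.

By (B.1), $w_m$ is the probability that a possibly terminating renewal process with step law $f$ visits $m$. For $0\le m\le n$, consider the event that it visits $m$ and then makes a finite step longer than $n$. These events are disjoint, so
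$$
\sum_{m\le n}w_m\le\Big(\sum_{i>n}f_i\Big)^{-1}\le Cn^{1-2\alpha}.\tag{B.2}
$$

Let $G_n=\sum_{1\le i\le j\le n}\eta_iZ_{i,j}$. By (3.4),
$$
\mathbb EG_n=\sum_{i=1}^n\Psi_{n-i}\ge cn^{1+\alpha}.
$$
Write $\eta_m=1+(\eta_m-1)$ in (2.2) and expand. For $m_1<\dots<m_k$, the coefficient of $\prod_l(\eta_{m_l}-1)$ in $G_n$ is
$$
\Psi_{m_1-1}\,\Psi_{n-m_k}\prod_{l=1}^{k-1}\psi_{m_{l+1}-m_l}.
$$
Products over different index sets are orthogonal. Using (3.4) and (B.2),
$$
\operatorname{Var}G_n\le v\,\Psi_n^4\sum_{1\le m\le m'\le n}w_{m'-m}\le Cn^{2+2\alpha}.
$$
The Paley–Zygmund inequality gives $\mathbb P(G_n\ge cn^{1+\alpha})\ge c$ for all $n$.

Keeping only the paths whose first step lands in $(n,2n]$, we obtain
$$
\sum_{n<j\le2n}Z_j\ge cn^{-1-\alpha}\sum_{n<i\le j\le2n}\eta_iZ_{i,j}.
$$
The last sum has the law of $G_n$, and these sums are independent for $n=1,2,4,\dots$. By the second Borel–Cantelli lemma, $\mathcal Z=\infty$ almost surely.

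*Step 3: proof of (3).* Put $W_n=\sum_{m\le n}Z_m\bar\phi_{n-m}$. Then $W_0=1$ and $W_n-W_{n-1}=D_n$, so $W$ is a nonnegative martingale.

If $V<1$, then $\sum_nw_n=1/(1-V)$, and $W$ is bounded in $L^2$. Suppose instead that $1<\kappa<2$, and choose $q\in(1,\kappa)$. Young's inequality gives $\sum_nY_n^2\le\sum_nZ_n^2$, so $\sum_nD_n^2\le4\sum_nZ_n^2$. By Burkholder's inequality and Lemma 6 with $r=2$,
$$
\sup_n\mathbb EW_n^q\le C\,\mathbb E\Big(\sum_nZ_n^2\Big)^{q/2}<\infty.
$$
In both cases, $W_n$ converges in $L^1$ to a limit $W_\infty$ with mean one.

Let $W_{m,n}$ be the variable $W_{n-m}$ built from $\eta_{m+1},\eta_{m+2},\dots$. Splitting at the first step gives
$$
W_n=\bar\phi_n+\sum_{m=1}^n\phi_m\eta_mW_{m,n}.
$$
Passing to the limit in $L^1$ yields $W_\infty=\sum_{m\ge1}\phi_m\eta_mW_{m,\infty}$. The time shifts of $W_\infty$ therefore form a stationary solution of (2.1) with $\omega=0$ and mean one. ∎
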